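\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sphere}{\mathbb S}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Weak Solutions of Fully Nonlinear Inverse Curvature Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a weak inverse curvature flow from every smooth bounded open
subset of $\RR^n$, for a class of fully nonlinear curvature functions that
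contains all quotients $(\sigma_k/\sigma_l)^{1/(k-l)}$. No convexity,
star-shapedness or connectedness is assumed. The flow is unique, its arrival
time is Lipschitz, and it is smooth and asymptotically round outside a ball
comparable with the initial set. For the mean curvature it is the flow of
Huisken and Ilmanen. For $\sigma_k/\sigma_{k-1}$, the integral of
$\sigma_{k-1}$ obeys the classical exponential law across all singularities.
The construction replaces the variational principle by a maximality
principle, which rests on a convex cone of functions of one more variable.
\end{abstract}

\section{Introduction and main results}

An inverse curvature flow moves a closed hypersurface of $\RR^n$ by
\begin{equation}\label{eq:flow}
 \partial_t x=\nu/F(\kappa),
\end{equation}
where $\nu$ is the outer normal and $F$ is a function of degree one of the
principal curvatures. For concave $F$, Gerhardt \cite{Ge} and Urbas \cite{Ur}
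proved that a star-shaped admissible hypersurface flows smoothly for all time
and becomes round. Guan and Li \cite{GL} deduced the quermassintegral
inequalities for star-shaped $k$-convex domains. Without star-shapedness the
smooth flow breaks down in general: already two disjoint spheres collide.

When $F$ is the mean curvature, Huisken and Ilmanen \cite{HI} continued the
flow by letting it jump at times selected by a minimization principle. Their
weak flow exists from every smooth bounded set, is unique, preserves the
exponential growth of area, and is eventually smooth \cite{HI2}. Moser
\cite{Mo} obtained it as a limit of $p$-harmonic functions. This theory and its
potential-theoretic form \cite{AFM} underlie the Minkowski inequality for
outward-minimizing domains. Minimizing hulls also enter the recent proofs for
mean-convex domains in $\RR^3$ in \cite{FM,LW}; see \cite{LL} for a different
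approach.

We know of no such theory for a fully nonlinear $F$. The closest work is that
of Wang and Yang \cite{WY1,WY2}. They introduced gradient-weighted Hessian
potentials, which take the place of Moser's functions for
$F=\sigma_k/\sigma_{k-1}$, and constructed them by perturbing the smooth flow
of a star-shaped domain. J.~Li \cite{Li} extended the use of the smooth flow to
spiral-star-shaped domains. In this article we construct the flow itself from
arbitrary domains. The difficulty is to decide when it jumps. A general $F$ has
no variational structure, and viscosity tests with nonzero gradient say nothing
about the region swept out by a jump.

Let $n\ge3$, and let $\Gamma\subset\RR^n$ be an open convex symmetric cone that
contains the positive cone and $(1,\dots,1,0)$. Let
$f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ be symmetric, concave and
homogeneous of degree one, with
\[
 f>0,\quad \partial_if>0\quad\text{in }\Gamma,\qquad
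 f=0\quad\text{on }\partial\Gamma,\qquad f(1,\dots,1,0)=1 .
\]
We study \eqref{eq:flow} for $F(\kappa)=f(\kappa,0)$, $\kappa\in\RR^{n-1}$.
Write $\sigma_j$ for the elementary symmetric polynomials and
$\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. The main examples are multiples of
$(\sigma_k/\sigma_l)^{1/(k-l)}$ on $\Gamma_k$, for $0\le l<k\le n-1$. We apply
$f$ and $F$ to symmetric forms through their eigenvalues. An inequality
$f(A)>0$ includes the assertion that these lie in $\Gamma$. The arrival time
$w$ of a smooth solution of \eqref{eq:flow} satisfies
\begin{equation}\label{eq:level}
 F\bigl(D^2w|_{Dw^\perp}\bigr)=|Dw|^2 .
\end{equation}
Points of $\RR^{n+1}$ are written $X=(x,z)$, and functions of $x$ are also
regarded as functions of $X$.

\begin{definition}\label{def}
A smooth function $\Phi$ on an open subset of $\RR^{n+1}$ is a \emph{barrier}
if at every point
\[
 f\bigl(D^2\Phi|_{e^\perp}\bigr)>|D\Phi|^2
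 \quad\text{for each unit vector $e$ with }D\Phi\in\RR e .
\]
A continuous function on an open set $U\subset\RR^n$ is a \emph{weak
subsolution} if on each compact subset of $U\times\RR$ it is a uniform limit of
barriers defined near that subset.

Let $\Omega\subset\RR^n$ be bounded and open, and put
$E=\RR^n\setminus\overline\Omega$. A \emph{weak solution with initial set
$\Omega$} is a weak subsolution $w\ge0$ on $\RR^n$ that vanishes on $\Omega$,
tends to $\infty$ at infinity, and is \emph{maximal} in $E$. This means that if
$u$ is a weak subsolution on an open set $U\subset E$ and $\{u>w\}$ is
precompact in $U$, then $u\le w$.
\end{definition}

The hypothesis on $\Omega$ in the following theorem holds for every nonempty
smooth bounded open set.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a nonempty union of open balls of radius $r_0$, with
$\overline\Omega\subset B_R$. There is exactly one weak solution $w$ with
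initial set $\Omega$. It has the following properties.
\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=*]
\item $w$ is Lipschitz with constant $1/r_0$. It solves \eqref{eq:level} in $E$
in the viscosity sense, for test functions with nonzero gradient. Enlarging
$\Omega$ decreases $w$. For $t>0$, the function $(w-t)_+$ is the weak solution
with initial set $\{w<t\}$.
\item If a smooth solution of \eqref{eq:flow} starting from $\partial\Omega$
exists for all time and foliates $\overline E$, then $w$ is its arrival time.
If $\partial\Omega$ is smooth with $F>0$, and $w>0$ in $E$, then the weak and
smooth flows agree for a short time.
\item There are $\rho=\rho(\Omega)>0$ and constants $C,C_j$ depending only on
$n,f,j$ such that $w$ is smooth and has no critical points in $\{|x|\ge CR\}$.
In this region
\[
 \bigl|D^j\bigl(w-\log(|x|/\rho)\bigr)\bigr|\le C_jR\,|x|^{-1-j},\qquad j\ge0 .
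\]
\item If $f=\sigma_1/(n-1)$ and $\Omega$ is smooth, then $(n-1)w$ agrees in $E$
with the weak inverse mean curvature flow of Huisken and Ilmanen.
\end{enumerate}
\end{theorem}

For the quotient flow of \cite{GL,WY1} the jumps conserve a curvature integral,
just as the jumps in \cite{HI} conserve area. Write
$H_j=\sigma_j(\kappa)/\binom{n-1}{j}$ and $\Sigma_t=\{w=t\}$. Call $t>0$ a
\emph{regular time} if $w$ is smooth with $Dw\ne0$ near $\Sigma_t$. All large
times are regular by (W3).

\begin{theorem}\label{thm:quotient}
Let $1\le k\le n-1$ and $f=\frac{k}{n-k}\,\sigma_k/\sigma_{k-1}$, so that
$F=H_k/H_{k-1}$. Let $\Omega$, $w$ and $\rho$ be as in Theorem~\ref{thm:main}.
Every smooth bounded open set $G\supset\Omega$ satisfies
\begin{equation}\label{eq:enclosing}
 \rho^{\,n-k}\le\frac1{|\Sphere^{n-1}|}\int_{\partial G}(H_{k-1})_+ ,
\end{equation}
and at every regular time
\begin{equation}\label{eq:law}
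 \frac1{|\Sphere^{n-1}|}\int_{\Sigma_t}H_{k-1}=(\rho e^t)^{n-k}.
\end{equation}
Moreover, each regular level minimizes $\int(H_{k-1})_+$ among the boundaries
of smooth bounded open sets that contain $\{w<t\}$.
\end{theorem}

The law \eqref{eq:law} holds whatever jumps or changes of topology occur
between regular times. For a star-shaped strictly $k$-convex domain, (W2)
identifies $(n-k)w$ with the limit of the functions $-(p-1)\log u_p$ of
\cite{WY1}. We do not prove convergence of those potentials on other domains.
Nor do we settle the quermassintegral inequalities for general $k$-convex
domains, which motivate \cite{WY1,WY2}.

The main observation is that $\Phi$ is a barrier on a compact set exactly when
$e^{N\Phi}$ lies in a certain convex cone for large $N$. Barriers can therefore
be glued, although the level-set operator is not concave in the gradient.
Several other ingredients are classical. The extra variable comes from the
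elliptic regularization in \cite{HI}. Maximal subsolutions, and the comparison
of an envelope with averages of its translates, follow Bedford and Taylor
\cite{BT}. Cones defined by restricting the Hessian to all planes of a fixed
dimension were studied by Harvey and Lawson \cite{HL}. The reflection argument
is that of Chow and Gulliver \cite{CG}, and the comparison of curvature
integrals by gluing is modelled on Trudinger and Wang \cite{TW}.

Section~\ref{sec:prelim} develops the calculus of barriers and weak
subsolutions. Section~\ref{sec:exist} constructs the flow and compares it with
the known ones. Section~\ref{sec:regular} treats its behavior at infinity and
completes the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:quotient} is
proved in Section~\ref{sec:quotient}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Barriers and a convex cone}

In this subsection we show that the maximum of two barriers can be smoothed.
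For a symmetric form $A$ on $\RR^{n+1}$ with eigenvalues
$\lambda_1\le\dots\le\lambda_{n+1}$, put
$\tilde f(A)=f(\lambda_1,\dots,\lambda_n)$. By Cauchy interlacing, $\tilde f(A)>0$
if and only if $f(A|_{e^\perp})>0$ for all unit vectors $e$, and then
\[
 \tilde f(A)=\min_{|e|=1}f(A|_{e^\perp}).
\]
Hence $\tilde f$ is increasing and superadditive on the cone where it is
positive.

\begin{lemma}[Exponential form]\label{lem:exp}
A smooth function $\Phi$ is a barrier near a compact set $K$ if and only if,
for all large $N$, the function $V=e^{N\Phi}$ satisfies
\begin{equation}\label{eq:cone}
 \tilde f(D^2V)>\frac{|DV|^2}{NV}\qquad\text{on }K .
\end{equation}
In particular, being a barrier on $K$ is an open condition in $C^2(K)$.
\end{lemma}

\begin{proof}
The inequality reads $\tilde f(D^2\Phi+N\,D\Phi\otimes D\Phi)>|D\Phi|^2$.
Restriction to $e^\perp$ shows that it implies the barrier condition.
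Conversely, let $\Phi$ be a barrier. At a critical point the inequality holds
for every $N$. At any other point the $n$ smallest eigenvalues of
$D^2\Phi+N\,D\Phi\otimes D\Phi$ converge, as $N\to\infty$, to those of
$D^2\Phi|_{D\Phi^\perp}$. So it holds there for large $N$. The inequality is
open in the point and persists when $N$ increases, and $K$ is compact.
\end{proof}

\begin{lemma}[Regularized maximum]\label{lem:max}
Let $\Phi_1,\Phi_2$ be barriers near a compact set $K$, and let $\delta>0$.
There is a barrier $\Phi$ near $K$ with
$0\le\Phi-\max(\Phi_1,\Phi_2)\le\delta$, which equals the maximum wherever
$|\Phi_1-\Phi_2|\ge\delta$.
\end{lemma}

\begin{proof}
Let $\varrho$ be a smooth probability density supported in $(1/2,2)$ with mean
one. Put
\[
 \mathcal M(a,b)=\int\max(a,sb)\,\varrho(s)\,ds,\qquad a,b>0 .
\]
This function is smooth, convex, nondecreasing and homogeneous of degree one.
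It lies between $\max(a,b)$ and $2\max(a,b)$, and equals $\max(a,b)$ when
$a/b\notin(1/2,2)$. Take $N\ge\delta^{-1}\log2$ so large that
$V_i=e^{N\Phi_i}$ satisfy \eqref{eq:cone}, and set $V=\mathcal M(V_1,V_2)$.
Write $\mathcal M_i$ for the partial derivatives. Then
$D^2V\ge\sum\mathcal M_iD^2V_i$ and $V=\sum\mathcal M_iV_i$. Superadditivity
and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:maxcalc}
 \tilde f(D^2V)\ge\sum_i\mathcal M_i\,\tilde f(D^2V_i)
 >\sum_i\mathcal M_i\frac{|DV_i|^2}{NV_i}\ge\frac{|DV|^2}{NV}.
\end{equation}
Take $\Phi=N^{-1}\log V$.
\end{proof}

We call $\Phi$ a regularized maximum of width $\delta$. The construction
commutes with adding a common function to $\Phi_1$ and $\Phi_2$.

\subsection{Weak subsolutions}

In this subsection we collect the operations that preserve weak subsolutions
and compare them with smooth solutions.

\begin{lemma}[Operations]\label{lem:ops}
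\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Weak subsolutions are preserved by locally uniform limits and by
similarities of $\RR^n$.
\item If $u$ is a weak subsolution and $g$ is nondecreasing and $1$-Lipschitz,
then $g(u)$ is a weak subsolution.
\item Constants are weak subsolutions. So are smooth functions with $Du\ne0$
and $F(D^2u|_{Du^\perp})\ge|Du|^2$.
\item Let $u$ and $v$ be weak subsolutions on $U$ and $U'\subset U$, with
$\{v\ge u\}$ closed in $U$. Then $\max(u,v)$, extended by $u$ outside $U'$, is
a weak subsolution on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because both sides of the barrier inequality scale alike. For
(b), approximate $g$ by smooth functions with $0<g'\le1$. If $\Phi$ is a
barrier and $D\Phi\in\RR e$, then
$D^2g(\Phi)|_{e^\perp}=g'D^2\Phi|_{e^\perp}$, so $g(\Phi)$ is a barrier. For
(c), the function $\delta|X|^2$ is a barrier on a given compact set when
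$\delta$ is small, and $\lambda u$ is a barrier for $0<\lambda<1$.

For (d), let $K\subset U\times\RR$ be compact. Choose a compact neighborhood
$K'\subset U'\times\RR$ of $K\cap\{v\ge u\}$. On $K\cap\partial K'$ we have
$v\le u-3\eta$ for some $\eta>0$. Approximate $u$ and $v$ by barriers within
$\delta<\eta$, and take their regularized maximum of width $\delta$ near
$K\cap K'$. Near $K\cap\partial K'$ it equals the approximation of $u$, by
which we extend it.
\end{proof}

By (c) and (d), $\log_+(|x-x_0|/r)$ is a weak subsolution on $\RR^n$.

\begin{lemma}[Comparison with smooth solutions]\label{lem:visc}
Let $u$ be a weak subsolution.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If a smooth $\psi$ touches $u$ from above at $x_0$ and $D\psi(x_0)\ne0$,
then $F(D^2\psi|_{D\psi^\perp})\ge|D\psi|^2$ at $x_0$.
\item Let $\psi$ be a smooth solution of \eqref{eq:level} with $D\psi\ne0$ on a
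compact region $\{a\le\psi\le b\}$ bounded by its two extreme levels. If $u$ is
defined near this region and $u\le a$ on $\{\psi=a\}$, then $u\le\psi$ in it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let barriers $\Phi_j$ converge to $u$ near $X_0=(x_0,0)$. For $\delta>0$ the
function $\Phi_j-\psi-\delta|X-X_0|^2$ has local maxima at points
$X_j\to X_0$. There $D\Phi_j\to D\psi(x_0)$ and
$D^2\Phi_j\le D^2\psi+2\delta I$. Let $j\to\infty$ and then $\delta\to0$ in the
barrier inequality. This gives (a), since $F=f(\cdot,0)$.

For (b), take a smooth $g$ on $[a,b)$ with $g(a)=a$, $g'>1$ and $g(s)\to\infty$
as $s\uparrow b$. At a positive maximum of $u-g(\psi)$, part (a) would give
$g'|D\psi|^2\ge g'^2|D\psi|^2$, which is false. Hence $u\le g(\psi)$. Now let
$g$ tend to the identity on $[a,b)$.
\end{proof}

Applying (b) to logarithms, we see that a weak subsolution on $\RR^n$ satisfies
\begin{equation}\label{eq:growth}
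 \max_{\overline B_s(x_0)}u\le\max_{\overline B_r(x_0)}u+\log(s/r),
 \qquad 0<r<s .
\end{equation}

\section{Existence, uniqueness and consistency}\label{sec:exist}

In this section we obtain the weak solution as an envelope and prove (W1), (W2)
and (W4).

\begin{lemma}[Comparison]\label{lem:comp}
Let $w$ be a weak solution, and let $U\subset E$ be open, possibly unbounded.
If $u\in C(\overline U)$ is a weak subsolution on $U$ and $u\le w$ on
$\partial U$, then $u\le w$ in $U$. In particular, a weak solution is
determined by its initial set and decreases when that set is enlarged.
\end{lemma}

\begin{proof}
For $T,\delta>0$, the function $\min(u,T)-\delta$ is a weak subsolution. It
exceeds $w$ only on a precompact subset of $U$, because $w\to\infty$. By
maximality it is at most $w$. Let $T\to\infty$ and $\delta\to0$.
\end{proof}

\begin{proposition}[Existence]\label{prop:exist}
Under the hypotheses of Theorem~\ref{thm:main} a weak solution exists and
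satisfies \textup{(W1)} and \textup{(W2)}.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the family of weak subsolutions on $\RR^n$ that are
nonpositive on $\Omega$, and set $w=\sup\mathcal A$. Since
$\log_+(|x|/R)\in\mathcal A$, we have $w\ge0$, $w=0$ on $\Omega$, and
$w\to\infty$. By \eqref{eq:growth}, $w$ is finite.

Every $x\in\Omega$ lies in a ball of radius $r_0$ contained in $\Omega$. So
\eqref{eq:growth} gives $u(x+y)\le|y|/r_0$ for $u\in\mathcal A$ and
$y\in\RR^n$. Thus $u(\cdot+y)-|y|/r_0\in\mathcal A$, and $w$ is Lipschitz with
constant $1/r_0$. The family $\mathcal A$ is closed under finite maxima. By
Dini's theorem $w$ is a locally uniform limit of its members, so
$w\in\mathcal A$.

Let $u$ be a weak subsolution on $U\subset E$ with $\{u>w\}$ precompact in $U$.
For $\delta>0$, Lemma~\ref{lem:ops}(d) shows that
$\max(w,u-\delta)\in\mathcal A$. Hence $u\le w$, and $w$ is a weak solution.

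The viscosity subsolution property is Lemma~\ref{lem:visc}(a). Suppose that
$\psi$ touches $w$ from below at $x_0\in E$, with $D\psi\ne0$ and
$F(D^2\psi|_{D\psi^\perp})>|D\psi|^2$ there. For small $\delta$ and $r$, the
function $\psi+\delta(r^2/2-|x-x_0|^2)$ is a weak subsolution on $B_r(x_0)$. It
exceeds $w$ on a nonempty precompact subset, contrary to maximality. Finally,
$(w-t)_+$ is a weak subsolution, and it equals $w-t$ outside $\{w<t\}$, so it
is maximal there. This proves (W1).

Let $u$ be the arrival time of a smooth flow from $\partial\Omega$.
Lemma~\ref{lem:visc}(b) gives $w\le u$ on any collar $\{0\le u\le b\}$ that the
flow foliates. If it foliates $\overline E$, then Lemma~\ref{lem:comp} gives
$u\le w$. In the second situation of (W2), the smooth flow exists for a short
time and foliates such a collar. Moreover $w\ge\eta>0$ on $\{u=b\}$ and beyond
the collar. Lemma~\ref{lem:comp} gives $\min(u,\eta)\le w$ in the collar. So
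the two flows agree up to time $\eta$.
\end{proof}

\begin{proposition}[The mean curvature case]\label{prop:HI}
Property \textup{(W4)} holds.
\end{proposition}

\begin{proof}
Put $m=n-1$. In \cite{HI}, a locally Lipschitz function $u$ is a variational
subsolution if
\begin{equation}\label{eq:HI}
 \int\bigl(1+u-v\bigr)|Du|\le\int|Dv|
\end{equation}
for all locally Lipschitz $v\le u$ that differ from $u$ in a compact set, the
integrals being taken over that set. Supersolutions are defined with $v\ge u$.
By \cite[Theorem~3.1]{HI} and its proof, there is a proper function $u_*\ge0$
on $\overline E$, vanishing on $\partial\Omega$, with both properties. It is a
locally uniform limit of smooth solutions of
\[
 \Div\frac{Du_i}{\sqrt{\eps_i^2+|Du_i|^2}}=\sqrt{\eps_i^2+|Du_i|^2},
 \qquad\eps_i\to0 .
\]
For $0<\lambda<1$ the functions $\lambda(u_i-\eps_iz)/m$ are barriers. Thus
$u_*/m$ is a weak subsolution on $E$, and $u_*\le mw$ by Lemma~\ref{lem:comp}.

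Conversely, let $u$ be a Lipschitz weak subsolution. We claim that $mu$
satisfies \eqref{eq:HI}. By Lemma~\ref{lem:exp} the approximating barriers
$\Phi$ can be chosen to be Morse functions. Then $\nu=D\Phi/|D\Phi|$ satisfies
$\Div\nu\ge m|D\Phi|$ in distributions. For Lipschitz $v\le\Phi$ and a cutoff
$\chi\ge0$, testing with $\chi(\Phi-v)$ gives
\[
 \int\chi\bigl(1+m(\Phi-v)\bigr)|D\Phi|\le\int\chi|Dv|+\int|D\chi|(\Phi-v).
\]
Given a competitor $v\le u$, apply this to $v$ minus small constants and let
$\Phi\to u$. By lower semicontinuity the inequality holds with $u$ in place of
$\Phi$. Take $\chi=\chi_0(x)\chi_1(z/L)$ with $\chi_0=1$ near the support of
$u-v$. Dividing by $L$ and letting $L\to\infty$ proves the claim.

The proof of \cite[Theorem~2.2(i)]{HI} shows that a variational subsolution
which exceeds a variational supersolution only on a precompact set lies below
it. Apply this to $m\min(w,T)-\delta$ and $u_*$. It follows that $mw\le u_*$.
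\end{proof}

\section{Behavior at infinity and proof of Theorem~\ref{thm:main}}
\label{sec:regular}

In this section we show by reflection that distant levels are radial graphs
close to spheres. We then use a small perturbation theorem to prove that they
are smooth.

\begin{lemma}[Reflection]\label{lem:reflect}
If $|y|^2-|x|^2\ge2R|y-x|$, then $w(x)\le w(y)$. There is $\rho>0$ such that
\begin{equation}\label{eq:asym}
 |x|-2R\le\rho\,e^{w(x)}\le|x|+2R\qquad\text{for all }x\in\RR^n .
\end{equation}
\end{lemma}

\begin{proof}
For $x\ne y$, the hypothesis says that the open half-space of points closer to
$y$ than to $x$ misses $B_R$. Compare $w$ with its reflection on this
half-space by Lemma~\ref{lem:comp}. This gives the first assertion.

Let $\overline M(s)=\max_{|x|\le s}w$ and $\underline M(s)=\min_{|x|\ge s}w$.
The first assertion applies whenever $|y|\ge|x|+2R$. Hence
\[
 \underline M(s)\le\overline M(s)\le\underline M(s+2R).
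\]
By \eqref{eq:growth}, $\overline M(s)-\log s$ is nonincreasing. For $s\ge R$,
Lemma~\ref{lem:comp} gives $w\ge\underline M(s)+\log(|x|/s)$ outside $B_s$. So
$\underline M(s)-\log s$ is nondecreasing on $[R,\infty)$. The two differences
therefore have a common finite limit $-\log\rho$. Consequently
$\overline M(s)\le\underline M(s+2R)\le\log((s+2R)/\rho)$ for all $s$, and
$\underline M(s)\ge\overline M(s-2R)\ge\log((s-2R)/\rho)$ for $s>2R$.
\end{proof}

We use the theorem of Yu Wang \cite[Theorem~1.1]{Wa}, which is the parabolic
form of Savin's theorem \cite{Sa}. Let $\mathcal G(A,p,y)$ be smooth and
uniformly elliptic near $A=0$, $p=0$, with $\mathcal G(0,0,y)=0$. Given
$\alpha\in(0,1)$ and $\delta>0$, there is $\mu>0$ with the following property.
A continuous viscosity solution of $v_t=\mathcal G(D^2v,Dv,y)$ in the unit
parabolic cylinder with $|v|\le\mu$ has parabolic $C^{2,\alpha}$ norm at most
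$\delta$ in the half cylinder. The proof uses only test functions whose
derivatives lie in a fixed neighborhood of zero, so $\mathcal G$ need only be
defined there.

\begin{proposition}[Eventual smoothness]\label{prop:smooth}
Property \textup{(W3)} holds.
\end{proposition}

\begin{proof}
Let $|x|>R$ and $\lambda>1$. If $\xi$ is close to the midpoint of $x$ and
$\lambda x$, Lemma~\ref{lem:reflect} gives $w(x)\le w(\xi)\le w(\lambda x)$. So
$w(x)<w(\lambda x)$, unless the level $\{w=w(x)\}$ has interior points. Only
countably many levels have interior points. Choose another one, $\Sigma_{t_1}$,
with $\overline M(3R)<t_1<\overline M(3R)+1$.

For $1<\lambda<2$, compactness gives $\eta>0$ such that
$w(x/\lambda)+\eta\le w(x)$ on $\Sigma_{t_1}$. By Lemma~\ref{lem:comp} the same
inequality holds in $\{w>t_1\}$. Thus $w$ increases strictly along rays in this
region, and its levels there are radial graphs
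\[
 \log|x|=t+\log\rho+v(\omega,t),\qquad\omega\in\Sphere^{n-1},\quad t>t_1,
\]
with $v$ continuous. By \eqref{eq:asym} we have $\rho e^{t_1}\le CR$ and
$|v|\le CR/(\rho e^t)$.

Put $\gamma=(I+\nabla v\otimes\nabla v)^{-1/2}$, with derivatives taken on the
sphere. For radial graphs, \eqref{eq:flow} becomes
\begin{equation}\label{eq:graph}
 v_t=\frac{1+|\nabla v|^2}{F\bigl(I-\gamma\,\nabla^2v\,\gamma\bigr)}-1 .
\end{equation}
A test function for $v$ with small derivatives defines a smooth family of
radial graphs moving outward. Their arrival time has nonzero gradient and
touches $w$ from the opposite side. So by (W1), $v$ solves \eqref{eq:graph} in
the viscosity sense for such tests.

The right side of \eqref{eq:graph} vanishes at zero, and it is smooth and
uniformly elliptic nearby. Apply the theorem just quoted in coordinate charts.
It shows that $v$ is small in $C^{2,\alpha}$ once $\rho e^t\ge CR$. Schauder
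estimates then bound each derivative of $v$ by $C_jR/(\rho e^t)$. In particular
$v_t>-1/2$ if $C$ is large. Solving $w=\log(|x|/\rho)-v(x/|x|,w)$ for $w$ gives
(W3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Uniqueness and monotonicity follow from Lemma~\ref{lem:comp}.
Proposition~\ref{prop:exist} gives existence, the rest of (W1), and (W2).
Properties (W3) and (W4) are Propositions~\ref{prop:smooth} and~\ref{prop:HI}.
\end{proof}

\section{The quotient flow and proof of Theorem~\ref{thm:quotient}}
\label{sec:quotient}

In this section $c=(n-k)/k$ and $f=\sigma_k/(c\,\sigma_{k-1})$. We prove that
$\int\sigma_{k-1}$ grows at least at the classical rate by closing up the
levels of barriers. For the opposite bound we construct barriers that almost
solve the equation.

For a square matrix $A$, put $T_{-1}=0$ and $T_j(A)=\sigma_j(A)I-AT_{j-1}(A)$.
For every smooth vector field $Z$,
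\begin{equation}\label{eq:null}
 \Div\bigl(T_{j-1}(DZ)Z\bigr)=j\,\sigma_j(DZ),
\end{equation}
because $T_{j-1}(DZ)$ is divergence-free.

\subsection{The lower bound for the growth}

\begin{proposition}[Growth of subsolutions]\label{prop:lower}
If $t<T$ are regular times, then
\[
 \int_{\Sigma_T}\sigma_{k-1}\ge e^{(n-k)(T-t)}\int_{\Sigma_t}\sigma_{k-1}.
\]
\end{proposition}

\begin{proof}
First let $\Phi$ be a barrier with regular values $a<b$ such that
$\{a\le\Phi\le b\}$ is compact. Let $h$ be the shape operator of its levels and
$P(s)=\int_{\{\Phi=s\}}\sigma_{k-1}(h)$. We claim that
\begin{equation}\label{eq:closed}
 P(b)\ge e^{(n-k)(b-a)}P(a).
\end{equation}
After a small interior perturbation we may assume that $\Phi$ is Morse. Apply
\eqref{eq:null} to $\nu=D\Phi/|D\Phi|$. The field $T_{k-1}(D\nu)\nu$ has normal
component $\sigma_{k-1}(h)$ and divergence $k\sigma_k(h)$. At distance $r$ from
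a critical point we have $|D\nu|\le C/r$. Since $k\le n-1$, critical points
contribute no flux. So $P$ is absolutely continuous, and
\[
 P'(s)=k\int_{\{\Phi=s\}}\frac{\sigma_k(h)}{|D\Phi|}\ge(n-k)P(s).
\]
This proves \eqref{eq:closed}.

We now construct a barrier whose two extreme levels are long capped cylinders
over $\Sigma_t$ and $\Sigma_T$. Choose $\tau>0$ so that $w$ is smooth and has no
critical points near the disjoint collars
\[
 K_1=\{|w-t|\le\tau\},\qquad K_2=\{|w-T|\le\tau\}.
\]
There $w$ is a classical solution. Fix $0<\lambda<1$ and
$0<\delta<\min(\lambda,1-\lambda)\tau/8$, with $\delta<1$. Put
$a=\lambda t+\delta$, $b=\lambda T+\delta$, and
\[
 \ell_1=a+\tfrac\lambda2(w-t),\qquad\ell_2=b+\tfrac{1+\lambda}2(w-T).
\]
These are barriers over $K_1$ and $K_2$. They lie below $\lambda w-\delta$ on
$\{w=t+\tau\}$ and $\{w=T-\tau\}$, respectively.

Let $\zeta$ be smooth and convex, zero on $(-\infty,0]$ and positive elsewhere,
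with $\zeta'^2\le4\zeta$. For $L>1$ set
\[
 \Theta=1+|x|^2+\zeta(|z|-L),\qquad\Psi=\tfrac14\log\Theta-C_0 .
\]
The restriction of $D^2\Theta$ to any hyperplane has eigenvalues at least
$(0,2,\dots,2)$, and $|D\Theta|^2\le4\Theta$. Hence $\Psi$ is a barrier. Choose
$C_0$ and $C_1$, independent of $L$, so that over $\{w\le T+\tau\}$ we have
$\Psi\le-1$ for $|z|\le L$ and $\Psi>b$ for $|z|\ge L+C_1$.

Let $\Psi_i$ be a regularized maximum of $\ell_i$ and $\Psi$ over $K_i$. Take
it of width $\delta/4$, with the parameter $N$ independent of $L$. Let $\Phi_0$
be a barrier within $\delta/8$ of $\lambda w$ on
$\{w\le T+\tau,\ |z|\le L+C_1\}$. Define $\Phi$ as a regularized maximum, of one
very small width, of $\Phi_0$ with $\Psi_i$ over $K_i$, and of $\Phi_0$ with
$\Psi$ elsewhere.

Over $\{w=t+\tau\}$ and $\{w=T-\tau\}$ these definitions match, because
$\Phi_0$ dominates wherever $\Psi_i\ne\Psi$. Over $\{w=t-\tau\}$ they can
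differ only where $\Phi<a$. Thus $\Phi$ is a barrier near the compact set
$\{a\le\Phi\le b\}$.

The level $\{\Phi=a\}$ lies over $\{w\le t\}$, and $\{\Phi=b\}$ lies over
$\{w\le T\}$. On each of them $\Phi_0$ is smaller than $\Phi$ by at least
$\delta/2$. So these levels are determined by $\Psi_1,\Psi_2,\Psi$. They
consist of $\Sigma_t\times[-L,L]$ and $\Sigma_T\times[-L,L]$, with ends that up
to translation do not depend on $L$. They are regular, since
$\partial_z\Psi\ne0$ for $|z|>L$. Therefore
\[
 P(a)=2L\int_{\Sigma_t}\sigma_{k-1}+O(1),\qquad
 P(b)=2L\int_{\Sigma_T}\sigma_{k-1}+O(1).
\]
Insert this in \eqref{eq:closed}, let $L\to\infty$, and then let $\lambda\to1$.
\end{proof}

\subsection{The upper bound}

We use the quotient $Q=\sigma_{k+1}/\sigma_k$ on symmetric forms on $\RR^{n+1}$
with eigenvalues in $\Gamma_{k+1}$. It is concave and strictly increasing, and
it tends to zero on the boundary of the cone \cite{CNS,HS}. If
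$A\in\Gamma_{k+1}$ and $|e|=1$, then $A|_{e^\perp}\in\Gamma_k$. Also
\begin{equation}\label{eq:rankone}
 \sigma_j(A+s\,e\otimes e)=\sigma_j(A)+s\,\sigma_{j-1}(A|_{e^\perp}).
\end{equation}
So whenever $A|_{e^\perp}\in\Gamma_k$, the form $A+s\,e\otimes e$ lies in
$\Gamma_{k+1}$ for large $s$, and $Q(A+s\,e\otimes e)$ increases strictly to
$c\,f(A|_{e^\perp})$.

\begin{proposition}[Bound for the asymptotic radius]\label{prop:upper}
Every nonempty smooth bounded open set $\Omega$ satisfies
\[
 \binom{n-1}{k-1}|\Sphere^{n-1}|\,\rho(\Omega)^{n-k}
 \le\int_{\partial\Omega}(\sigma_{k-1})_+ .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an envelope.} Fix $T>0$ with $\rho e^T>3R$, and a small
$\delta>0$. Let $d$ be the distance to $\Omega$. The function
\[
 \phi_0=\tfrac14\log\frac{1+|x|^2}{1+R^2}
\]
is a barrier, by the computation made for $\Psi$ above. It is nonpositive on
$B_R$, so $\phi_0\le w$. Choose $\Lambda$ with $\phi_0>T+2$ for
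$|x|\ge\Lambda$. Choose a smooth obstacle $\psi\ge\max(\phi_0,0)$ that vanishes
on $\Omega$, is a convex nondecreasing function of $d$ for $d\le\delta$, is at
least $T+2$ for $d\ge\delta$, and equals $\phi_0$ for $|x|\ge\Lambda$. Let $K$
be its Lipschitz constant.

For small $\eps>0$, the function $\phi_0-\eps z$ is a barrier over
$\overline B_{\Lambda+2}$. For large $N$, let $\mathcal S$ be the set of
positive continuous functions $v$ on $B_{\Lambda+2}$ such that
$V=v(x)e^{-N\eps z}$ satisfies
\[
 \tr\bigl(DQ(A)\,D^2V\bigr)\ge\frac cN\bigl(2\ip{\xi}{DV}-|\xi|^2V\bigr)
\]
in distributions, for all $A\in\Gamma_{k+1}$ and $\xi\in\RR^{n+1}$. For
$v\in C^{1,1}$ this is equivalent to
\begin{equation}\label{eq:Q}
 D^2V\in\Gamma_{k+1},\qquad Q(D^2V)\ge\frac{c\,|DV|^2}{NV}
 \qquad\text{almost everywhere}.
\end{equation}
The condition is local. It is preserved by translations, positive linear
combinations, mollification and locally uniform limits. It is also preserved by
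maxima, as one sees by applying the computation \eqref{eq:maxcalc} to
mollifications. By \eqref{eq:rankone}, $e^{N\phi_0}\in\mathcal S$ for large $N$.

Let $v=e^{N\phi}$ be the supremum of all $v'\in\mathcal S$ with
$e^{N\phi_0}\le v'\le e^{N\psi}$. For such a $v'$ and small $y$, the functions
\[
 e^{-NK|y|}v'(\cdot+y),\qquad
 \frac{v'(\cdot+y)+v'(\cdot-y)}{2(1+C_N|y|^2)}
\]
lie below $e^{N\psi}$ on $B_{\Lambda+1}$. Their maxima with $e^{N\phi_0}$,
extended by $e^{N\phi_0}$, are again competitors. The first family shows that
$|D\phi|\le K$, so $v\in\mathcal S$ by Dini's theorem. The second shows that
$v$ is semiconcave. Since $\Delta V\ge0$, we conclude that $v\in C^{1,1}$.

Equality holds in \eqref{eq:Q} almost everywhere on $\{\phi<\psi\}$. Indeed,
suppose it is strict at a point $x_0$ of this set where $v$ has a second-order
Taylor expansion. Add $\eta(r^2/2-|x-x_0|^2)$ to the Taylor polynomial, with
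$\eta$ and then $r$ small. Its maximum with $v$ on $B_r(x_0)$ gives a
competitor that exceeds $v$ at $x_0$, a contradiction.

\emph{Step 2: the defect.} Put
\[
 g=\sqrt{\eps^2+|D\phi|^2},\qquad Z=D\phi/g,\qquad S_j=\sigma_j(DZ),\qquad
 \mathcal E=S_k-c\,g\,S_{k-1}.
\]
The eigenvalues of $DZ$ are the principal curvatures of the levels of
$\phi-\eps z$. By \eqref{eq:rankone} and \eqref{eq:Q} they lie in $\Gamma_k$,
and $0\le\mathcal E\le S_k$. On $\{\phi<\psi\}$, equality in \eqref{eq:Q} and
formula \eqref{eq:rankone} give
\begin{equation}\label{eq:defect}
 Ng^{k+2}\mathcal E=c\,g^2\sigma_k(D^2\phi)-\sigma_{k+1}(D^2\phi).
\end{equation}
For smooth $\phi$ we have
$g^{k+2}S_k=\ip{T_k(D^2\phi)D\phi}{D\phi}+\eps^2\sigma_k(D^2\phi)$, and hence
\[
 \Div\bigl(g^2T_{k-1}(D^2\phi)D\phi\bigr)
 =(k+2)g^2\sigma_k(D^2\phi)-2g^{k+2}S_k .
\]
The integrated forms of this identity and of \eqref{eq:null} extend to
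$C^{1,1}$ functions by mollification.

Since $\phi=\phi_0$ for $|x|\ge\Lambda$, the integrals of $S_k$, $S_{k-1}$ and
$\sigma_{k+1}(D^2\phi)$ over $B_{\Lambda+1}$ are bounded independently of $N$
and $\eps$. As $g\le K+1$ and $S_k\ge0$, the same holds for the integral of the
right side of \eqref{eq:defect}. On the contact set $\{\phi=\psi\}$ the first
two derivatives of $\phi$ and $\psi$ agree almost everywhere, so that right
side is uniformly bounded there. It follows that
\[
 \int_{\{\phi<\psi\}}\mathcal E\le C\eps^{-k-2}/N .
\]
Choose $N$ so large that this is at most $\eps$.

The part of the contact set where $\phi\le T+1$ lies in $\{d\le\delta\}$, and
$\phi\ge0$ on it. The field associated with $\psi$ vanishes in $\Omega$ and has
the form $s(d)Dd$ for $0<d\le\delta$, where $0\le s\le1$ and $s'\ge0$. In terms
of the curvatures $\kappa_d$ of the parallel hypersurfaces, its function $S_k$
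equals
\[
 s^k\sigma_k(\kappa_d)+s's^{k-1}\sigma_{k-1}(\kappa_d).
\]
So the integral of $kS_k$ over this part of the contact set is at most
$\int_{\partial\Omega}(\sigma_{k-1})_++C_\Omega\delta$.

Let $\chi$ be smooth and nonincreasing, equal to one on $(-\infty,T]$ and to
zero on $[T+1,\infty)$. Put $\beta(t)=e^{-(n-k)t}\chi(t)$. We have shown that
\begin{equation}\label{eq:small}
 k\int\beta(\phi)\,\mathcal E\le\int_{\partial\Omega}(\sigma_{k-1})_+
 +C_\Omega\delta+C\eps .
\end{equation}
Now replace $v$ by a sufficiently close mollification, and keep the notation.
Then $\phi$ is smooth on $\overline B_{\Lambda+1}$ and has changed by at most
$\eps$. The bounds above, including \eqref{eq:small}, persist. By
\eqref{eq:rankone} and \eqref{eq:Q}, $\phi-\eps z$ is a barrier.

\emph{Step 3: the flux.} Put $Y_j=T_{j-1}(DZ)Z$ and
$P(t)=k\int_{\{\phi<t\}}S_k$. By \eqref{eq:null}, $P(t)$ is the flux of $Y_k$
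through $\{\phi=t\}$ for almost every $t\le T+1$. Integrate
$\Div(\beta(\phi)Y_k)$ and use the coarea formula. This gives
\begin{equation}\label{eq:flux}
 \int(-\chi')e^{-(n-k)t}P(t)\,dt
 =k\int\beta\,\mathcal E+(n-k)\int\beta\,\bigl(gS_{k-1}-\ip{Y_k}{D\phi}\bigr).
\end{equation}
Let $\theta=\eps/g\in(0,1]$. From $Y_k=S_{k-1}Z-DZ\,Y_{k-1}$ and
$|Z|^2=1-\theta^2$ we obtain
\[
 gS_{k-1}-\ip{Y_k}{D\phi}=\eps\bigl(\theta S_{k-1}-\ip{Y_{k-1}}{D\theta}\bigr).
\]
After integration by parts, the last integral in \eqref{eq:flux} becomes
\[
 \eps\int\theta\bigl(k\beta S_{k-1}+\beta'\ip{Y_{k-1}}{D\phi}\bigr).
\]
The matrix $T_{k-2}(DZ)$ is nonnegative for the metric $(I-Z\otimes Z)^{-1}$,
and $Z$ is an eigenvector of this metric. Hence $\ip{Y_{k-1}}{D\phi}\ge0$.
Since $\beta'\le0$, the integral is at most $C\eps$. Together with
\eqref{eq:small} this yields
\begin{equation}\label{eq:fluxbound}
 \int(-\chi')e^{-(n-k)t}P(t)\,dt\le\int_{\partial\Omega}(\sigma_{k-1})_+
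 +C_\Omega\delta+C\eps .
\end{equation}

\emph{Step 4: comparison with a ball.} Let $\eps\to0$ along a sequence for
which $\phi$ converges uniformly to a function $u$. Since $\phi-\eps z$ is a
barrier, $u$ is a weak subsolution on $B_{\Lambda+1}$. It is nonpositive on
$\Omega$ and equals $\phi_0\le w$ near the outer sphere. So $u\le w$ by
Lemma~\ref{lem:comp}.

Fix $t\in[T,T+1]$ and $0<r<\rho e^t-2R$. By \eqref{eq:asym} there is $\eta>0$
such that $\phi\le t-3\eta$ on $B_r$ for small $\eps$. For small fixed
$\eta'>0$, the function
\[
 \phi_1=t-\eta+\eta'\bigl(|x|^2-(\Lambda+1)^2\bigr)
\]
is a barrier with values in $[t-2\eta,t-\eta]$ on $\overline B_{\Lambda+1}$.
Then $\phi_1-\eps z$ is also a barrier for small $\eps$.

A regularized maximum of $\phi-\eps z$ and $\phi_1-\eps z$ of width $\eta/2$
has the form $\tilde\phi-\eps z$. The function $\tilde\phi$ equals $\phi_1$ on
$B_r$, and differs from $\phi$ only on a compact subset of $\{\phi<t\}$. Using
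\eqref{eq:null} and $S_k[\tilde\phi]>0$, we get
\[
 P(t)=k\int_{\{\phi<t\}}S_k[\tilde\phi]\ge k\int_{B_r}S_k[\phi_1]
 \longrightarrow\binom{n-1}{k-1}|\Sphere^{n-1}|\,r^{n-k}
\]
as $\eps\to0$. Fatou's lemma and \eqref{eq:fluxbound} now give
\[
 \binom{n-1}{k-1}|\Sphere^{n-1}|\,\bigl(\rho-2Re^{-T}\bigr)^{n-k}
 \le\int_{\partial\Omega}(\sigma_{k-1})_++C_\Omega\delta .
\]
Let $\delta\to0$ and $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
If $\Omega\subset G$, then (W1) and (W3) give $\rho(\Omega)\le\rho(G)$. So
Proposition~\ref{prop:upper}, applied to $G$, proves \eqref{eq:enclosing}.

Let $t$ be a regular time. By (W1), the smooth set $\{w<t\}$ has asymptotic
radius $\rho e^t$. Its boundary satisfies $H_{k-1}>0$. Hence
Proposition~\ref{prop:upper} shows that the left side of \eqref{eq:law} is at
least the right side. For the opposite inequality let $T\to\infty$ in
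Proposition~\ref{prop:lower}. By (W3),
\[
 e^{-(n-k)T}\int_{\Sigma_T}H_{k-1}\longrightarrow|\Sphere^{n-1}|\,\rho^{n-k}.
\]
This proves \eqref{eq:law}. The minimizing property follows from
\eqref{eq:law} and from \eqref{eq:enclosing} applied to the initial set
$\{w<t\}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFM} V.~Agostiniani, M.~Fogagnolo and L.~Mazzieri, Minkowski
inequalities via nonlinear potential theory, \emph{Arch. Ration. Mech. Anal.}
244 (2022), 51--85.
\bibitem{BT} E.~Bedford and B.~A.~Taylor, The Dirichlet problem for a complex
Monge--Amp\`ere equation, \emph{Invent. Math.} 37 (1976), 1--44.
\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck, The Dirichlet problem
for nonlinear second order elliptic equations III, \emph{Acta Math.} 155
(1985), 261--301.
\bibitem{CG} B.~Chow and R.~Gulliver, Aleksandrov reflection and geometric
evolution of hypersurfaces, \emph{Comm. Anal. Geom.} 9 (2001), 261--280.
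\bibitem{FM} M.~Fogagnolo and L.~Mazzieri, A sharp total mean curvature
inequality in $\RR^3$, arXiv:2612.06586.
\bibitem{Ge} C.~Gerhardt, Flow of nonconvex hypersurfaces into spheres,
\emph{J. Differential Geom.} 32 (1990), 299--314.
\bibitem{GL} P.~Guan and J.~Li, The quermassintegral inequalities for
$k$-convex starshaped domains, \emph{Adv. Math.} 221 (2009), 1725--1732.
\bibitem{HL} F.~R.~Harvey and H.~B.~Lawson, $p$-convexity,
$p$-plurisubharmonicity and the Levi problem, \emph{Indiana Univ. Math. J.} 62
(2013), 149--169.
\bibitem{HI} G.~Huisken and T.~Ilmanen, The inverse mean curvature flow and the
Riemannian Penrose inequality, \emph{J. Differential Geom.} 59 (2001),
353--437.
\bibitem{HI2} G.~Huisken and T.~Ilmanen, Higher regularity of the inverse mean
curvature flow, \emph{J. Differential Geom.} 80 (2008), 433--451.
\bibitem{HS} G.~Huisken and C.~Sinestrari, Convexity estimates for mean
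curvature flow and singularities of mean convex surfaces, \emph{Acta Math.} 183
(1999), 45--70.
\bibitem{Li} J.~Li, The quermassintegral inequalities for $k$-convex
spiral-star-shaped domains, arXiv:2610.35394.
\bibitem{LL} J.~Li and X.~Li, Minkowski inequality for surfaces,
arXiv:2612.06212.
\bibitem{LW} T.~Luo and Y.~Wei, Mean width and the Minkowski inequality for
closed embedded surfaces, arXiv:2612.11337.
\bibitem{Mo} R.~Moser, The inverse mean curvature flow and $p$-harmonic
functions, \emph{J. Eur. Math. Soc.} 9 (2007), 77--83.
\bibitem{Sa} O.~Savin, Small perturbation solutions for elliptic equations,
\emph{Comm. Partial Differential Equations} 32 (2007), 557--578.
\bibitem{TW} N.~S.~Trudinger and X.-J.~Wang, Hessian measures II,
\emph{Ann. of Math.} 150 (1999), 579--604.
\bibitem{Ur} J.~Urbas, On the expansion of starshaped hypersurfaces by
symmetric functions of their principal curvatures, \emph{Math. Z.} 205 (1990),
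355--372.
\bibitem{WY1} Yi Wang and S.~Yang, Smooth exterior potentials for a
gradient-weighted Hessian equation, arXiv:2611.30948.
\bibitem{WY2} Yi Wang and S.~Yang, Higher-order Minkowski inequalities via
gradient-weighted Hessian potentials, arXiv:2611.30919.
\bibitem{Wa} Yu Wang, Small perturbation solutions for parabolic equations,
\emph{Indiana Univ. Math. J.} 62 (2013), 671--697.
\end{thebibliography}
\end{document}
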